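# Every Lorentzian manifold of dimension at least seven admits a complete Lorentzian metric

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that every manifold of dimension $\ge7$ which admits a Lorentzian metric admits a geodesically complete one. In particular, a closed connected manifold of such a dimension carries a complete Lorentzian metric if and only if its Euler characteristic vanishes. This answers, in these dimensions, a question recorded by Müller and Nardmann. We construct a Morse–Bott function whose critical manifolds are compact quotients of $\widetilde{SL}_2(\mathbb R)$ and use it as a time function away from them. Near them we insert an explicit metric with degenerate horizons generated by the horocycle flow.

## 1. Introduction. Statement of results

Every conformal class of Riemannian metrics contains a complete metric [NO], and even one of bounded geometry, as Müller and Nardmann proved [MN]. They also showed that a Lorentzian conformal class on a closed manifold may contain no complete metric. In [MN, Remark 3.10] they record a more basic open question: *does every manifold which admits a Lorentzian metric admit a complete one?*

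The difficulty lies with closed manifolds. A closed Lorentzian manifold is known to be complete if it is homogeneous [Mar], has constant curvature [Ca, Kl], is locally symmetric [AH], is a pp-wave [LS], or has a timelike conformal Killing field [RS]. Each of these criteria imposes a special structure on the whole manifold. The last one, for instance, forces a circle action, so it never applies to a hyperbolic manifold. Our construction needs special structure only near finitely many 3-dimensional submanifolds.

**1.1 Conventions.** Manifolds and metrics are $C^\infty$. Manifolds have no boundary, except for handlebodies and cobordisms. *Complete* means that all geodesics, whether timelike, null or spacelike, are defined on $\mathbb R$.

**1.2 Theorem.** *Let $M$ be a connected manifold which is either closed of dimension $\ge7$, or noncompact of dimension $\ge2$. If $M$ admits a Lorentzian metric, then it admits a complete time-orientable one.*

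A closed connected manifold admits a Lorentzian metric exactly when its Euler characteristic vanishes. Hence:

**1.3 Corollary.** *A closed connected manifold $M$ of dimension $\ge7$ admits a complete Lorentzian metric if and only if $\chi(M)=0$. In particular, every closed manifold of odd dimension $\ge7$ admits one.* ∎

*Remark.* The noncompact case is much easier and is included only to round off the statement. Since the torus and the Klein bottle carry complete flat metrics, the question now remains open only for closed manifolds of dimensions 3 to 6.

The closed case follows from two independent results.

**1.4 Definition.** Let $Z$ be a closed connected 3-manifold. A **$Z$-function** on a compact $n$-manifold is a smooth function $F$ whose critical set consists of finitely many copies of $Z$, lying on distinct levels. Each copy must have a neighborhood $Z\times B$ on which $F=\mathrm{const}+|z|^2-|y|^2$. Here $B$ is a ball around $0$ in $\mathbb R^j\times\mathbb R^l\ni(y,z)$, and $j+l=n-3$.

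**1.5 Theorem.** *Let $Z=\Gamma\backslash\widetilde{SL}_2(\mathbb R)$ for a cocompact lattice $\Gamma$, and let $F$ be a $Z$-function on a closed manifold $M$. Then $M$ has a complete time-orientable Lorentzian metric for which $dF$ is timelike outside any prescribed neighborhood of the critical set.*

**1.6 Theorem.** *Let $Z$ be the Brieskorn sphere $\Sigma(2,5,7)$. Every closed connected manifold $M$ of dimension $\ge7$ with $\chi(M)=0$ admits a $Z$-function.*

The method also applies to cobordisms. A change of spatial topology forces closed timelike curves [Ge], and under energy conditions it forces singularities [Ti]. Without energy conditions it need not cause any incompleteness:

**1.7 Corollary.** *Let $W$ be a compact connected cobordism of dimension $\ge7$ between nonempty closed connected Riemannian manifolds $(\Sigma_\pm,h_\pm)$, with $\chi(W,\Sigma_-)=0$. Attach a half-infinite cylinder to each of $\Sigma_\pm$. The resulting manifold has a complete time-orientable Lorentzian metric which equals $-dt^2+h_\pm$ on the cylinders.*

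Let us explain the role of $\widetilde{SL}_2(\mathbb R)$. Where $F$ is a time function, no geodesic can be imprisoned. Near a critical manifold there must be horizons, and rays spiralling towards a horizon are the classical source of incompleteness, as in the Clifton–Pohl and Misner spacetimes.

In our model, such a ray approaches the horizon $s=0$ with speed about $|e+s^4f|$, where $e,f$ are the momenta of the two horocycle flows. For $s\neq0$ this is the momentum of an elliptic element of $\mathfrak{sl}_2$, and $(e+s^4f)/s^2$ is an adiabatic invariant. The speed therefore decays like $s^2$, and the approach takes infinite affine time.

Theorem 1.6 is modelled on Asimov's round handle decompositions [As], whose critical manifolds are circles. Lemma 2.3 and the pairing argument in 2.5 adapt his ideas, and Lemma 2.4 uses Mazur's trick [Maz]. Completeness on quotients of $SL_2(\mathbb R)$ was studied through the equations for the momenta in [GL]. Compact horizons with prescribed generator flows appear in [CI]. The noncompact case follows the conformal method of Clarke [Cl] and Beem [Be], with a conformal factor supplied by [MN].

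Section 2 contains the topology and Section 3 the local model. The remaining proofs are in Section 4.

## 2. Handles along a homology sphere

In this section $Z=\Sigma(2,5,7)$.

**2.1 Fact.** *$Z$ is diffeomorphic to $\Gamma\backslash\widetilde{SL}_2(\mathbb R)$ for a cocompact lattice $\Gamma$* [Mi2]. *It bounds a contractible 4-manifold $A$ with exactly one handle of each index $0,1,2$* [AK].

**2.2 Definition.** Let $Y$ be a closed 3-manifold and $n=3+j+l$. A **$Y$-handle of index $j$** is a copy of $Y\times D^j\times D^l$ attached along $Y\times S^{j-1}\times D^l$.

As in ordinary Morse theory, a decomposition into $Z$-handles yields a $Z$-function.

**2.3 Lemma.** *Let $j,l\ge1$. Attaching disjoint handles $H,H'$ of indices $j$ and $j+3$ to a connected boundary component $\Sigma$ gives the same manifold as attaching a suitable $S^3$-handle of index $j$.*

*Proof.* Split $S^3$ into hemispheres $D_\pm$. An $S^3$-handle consists of the $j$-handle $D_-\times D^j\times D^l$, followed by the $(j+3)$-handle $D_+\times D^j\times D^l$.

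Write $H=D^j\times D^{l+3}$. Choose a small round 4-ball $B\subset D^4\subset D^{l+3}$ and the standard tube $S^3\times D^l$ around $\partial B$. Its product with $D^j$ is an $S^3$-handle inside $H$, with attaching map $\Phi_0$. The $j$-handle of this $S^3$-handle is a thin copy of $H$.

Its $(j+3)$-handle is attached along a framed sphere $S_0=\partial(D_+\times D^j)$, which is trivial. Indeed, $S_0$ bounds the disc $(B\times S^{j-1})\cup(D_-\times D^j)$, pushed into the new boundary. Its framing consists of the collar direction of that disc and $l-1$ normal vectors which extend over the disc.

The manifold $\Phi_0(S^3\times S^{j-1})$ and the attaching sphere $S'$ of $H'$ both have dimension $j+2$. Join a point of $\Phi_0(\operatorname{int}D_+\times S^{j-1})$ to $S'$ by an arc whose interior avoids these manifolds, the disc, and the thin $j$-handle. To find it, connect the attaching regions of $H$ and $H'$ outside their interiors, and continue radially in each region.

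Form the framed connected sum along the arc, first reflecting a coordinate of $H'$ if the orientations of the frames require it. This gives a new embedding $\Phi$ of $S^3\times S^{j-1}\times D^l$ into $\Sigma$. The $S^3$-handle attached by $\Phi$ has the same $j$-handle as before. Its $(j+3)$-handle is attached along $S_0\#S'$, which is isotopic to $S'$ as a framed sphere. ∎

**2.4 Lemma.** *Let $j,l\ge1$. Attaching an $S^3$-handle of index $j$ gives the same manifold as attaching a suitable $Z$-handle of index $j$. Moreover, $Z$ embeds in $S^4$.*

*Proof.* Let $A^\circ$ be $A$ without its open 0-handle. It arises from $S^3\times[0,1]$ by attaching a 1-handle and then a 2-handle. The attaching circle of the latter generates $\pi_1(S^1\times S^2)$.

After multiplication by $D^j$, this circle lies in $S^1\times S^2\times D^j$. That manifold has dimension $\ge4$, so the circle is isotopic to $S^1\times\{\text{point}\}$ and the handles cancel:
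$$A^\circ\times D^j\cong S^3\times[0,1]\times D^j\quad\text{relative to }S^3\times\{0\}\times D^j. \tag{1}$$
In particular $A\times D^1\cong D^5$, so the double of $A$ is $S^4$. Removing the two 0-handles gives
$$S^3\times D^1\cong A^\circ\cup(Z\times D^1)\cup A^\circ.$$

Thus the $S^3$-handle $(S^3\times D^1)\times D^j\times D^{l-1}$ consists of a $Z$-handle and two copies of $A^\circ\times D^j\times D^{l-1}$. Each copy is attached along $U\times D^{l-1}$, where $U=(Z\times D^j)\cup(A^\circ\times S^{j-1})$.

Under (1), $U$ corresponds to $(S^3\times\{1\}\times D^j)\cup(S^3\times[0,1]\times S^{j-1})$. After rounding corners, each copy is therefore a collar on its attaching region. Attaching it does not change the diffeomorphism type. ∎

**2.5 Proposition.** *Let $W$ be a compact connected cobordism of dimension $n\ge7$ with nonempty connected ends and $\chi(W,\partial_-W)=0$. Then $W$ arises from a collar of $\partial_-W$ by attaching $Z$-handles.*

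*Proof.* Choose a Morse function $F\colon W\to[0,1]$ whose critical values are distinct and ordered by index, with no critical points of index $0$ or $n$ [Mi1]. All its regular levels are connected. It has equally many critical points of even and of odd index.

A gradient-like field has a trajectory from $\partial_-W$ to $\partial_+W$. Hence there are arbitrarily many disjoint tubes $D^{n-1}\times[0,1]$ on which $F$ is the second coordinate.

In an unused tube we can create a cancelling pair of indices $(i,i+1)$, for $1\le i\le n-2$, with any prescribed critical values $0<t<t'<1$. To do so, create any such pair and conjugate by a diffeomorphism of $[0,1]$. The levels between $t$ and $t'$ change by a connected sum with $S^i\times S^{n-1-i}$, so they remain connected.

Call two critical points *matched* if they lie on the same level and have indices $j,j+3$ with $1\le j\le n-4$. An unmatched point of index $i$ on level $t$ can be matched, at the cost of creating one new unmatched point, in two ways.

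- **Up.** If $i\ge4$, create a pair of indices $(i-3,i-2)$ with its lower point on level $t$. The new unmatched point has index $i-2$ and lies on any prescribed higher level.
- **Down.** If $i\le n-4$, create a pair of indices $(i+2,i+3)$ with its upper point on level $t$. The new unmatched point has index $i+2$ and lies on any prescribed lower level.

Since $n\ge7$, these moves turn every even index into $2$ and every odd index into $5$. The cycles $2\to4\to2$ and $5\to3\to5$ each contain one move of each kind, so they carry an unmatched point to any desired level.

Pair each original even point with an odd one, and bring the two to a common level with indices $2$ and $5$. Use fresh levels throughout. At the end, every critical level contains exactly one matched pair. Apply 2.3 and 2.4 at each of these levels. ∎

*Proof of Theorem 1.6.* By 2.4, $M$ contains two disjoint copies of $Z\times D^{n-3}$. Regard them as $Z$-handles of indices $0$ and $n-3$. Since $\chi(Z)=\chi(M)=0$, Proposition 2.5 applies to their complement. ∎

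## 3. The model near a critical manifold

Now $Z=\Gamma\backslash\widetilde{SL}_2(\mathbb R)$ is any compact quotient.

**3.1 Notation.** Left-invariant vector fields descend to $Z$. The momenta of a suitable basis are fiberwise linear coordinates $m=(e,f,h)$ on $T^*Z$ with
$$\{h,e\}=e,\qquad\{h,f\}=-f,\qquad\{f,e\}=2h.$$
Put $|m|=|e|+|f|+|h|$, $k=(e+f)/2$ and $C=h^2-ef$. Then $C$ Poisson-commutes with $e,f,h$, and
$$h^2+\tfrac14(e-f)^2=C+k^2.$$
On $\mathbb R^j\times\mathbb R^l$ we use coordinates $x=(y,z)$, momenta $p=(p_y,p_z)$, and radii $r=|y|$, $\rho=|z|$. Either factor may have dimension zero.

**3.2 Definition.** Fix smooth functions on $[0,\infty)$ as follows:

- $a_0$ is nondecreasing, equals $r$ on $[0,\frac12]$, and equals $1$ on $[1,\infty)$;
- $s$ is nonincreasing, is constant on $[0,\frac12]$, and equals $5-r$ on $[1,\infty)$;
- $\zeta$ is concave, equals $t$ on $[0,\frac12]$, and equals $1$ on $[2,\infty)$.

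For small $\eta>0$ put
$$a(r)=a_0(r)\big(1-\eta s(r)^{11}\big),\qquad \varepsilon=\zeta\big(s(r)^4\big)\,\zeta\big(s(\rho)^4\big),\qquad X=\Big(-a(r)\frac yr,\ a(\rho)\frac z\rho\Big).$$
The function $a$ is nondecreasing and unbounded, and it equals $1$ only at $r=5$. Both $X$ and $\varepsilon$ are smooth. Define
$$E=e+\varepsilon f+X\cdot p,\qquad Q=E^2-|p|^2-h^2-\tfrac14(e-f)^2 .$$
The linear forms being squared are independent. Thus $-Q$ is the dual of a Lorentzian metric on $Z\times\mathbb R^j\times\mathbb R^l$, time-oriented by $E>0$. We call it the **model metric**. Its horizons are $r=5$ and $\rho=5$.

**3.3 Theorem.** *For sufficiently small $\eta$, every geodesic $\gamma\colon[0,\tau_*)\to Z\times\mathbb R^j\times\mathbb R^l$ of the model metric which is maximal to the right and stays in a compact set has $\tau_*=\infty$.*

The proof occupies the rest of this section. Geodesics are the trajectories of the Hamiltonian $Q/2$. With primes denoting derivatives in the affine parameter $\tau$,
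$$\begin{gathered}x'=EX-p,\qquad p'=-E\,(f\nabla\varepsilon+DX^{\mathsf T}p),\\ h'=E(e-\varepsilon f)-\tfrac12k(e-f),\qquad e'=-(2\varepsilon E-k)h,\qquad f'=(2E-k)h.\end{gathered}\tag{2}$$
The quantities $Q$, $C$, $L_y=|y\wedge p_y|$ and $L_z=|z\wedge p_z|$ are conserved.

The system has two symmetries, each of which changes the sign of $E$. The first exchanges $(y,p_y)$ with $(z,p_z)$ and replaces $(e,f)$ by $(-e,-f)$, thereby exchanging $j$ and $l$. The second replaces $(\tau,p,m)$ by $(-\tau,-p,-m)$. Their composition is called **reversal**. It reverses time, preserves $E$, and exchanges $r$ with $\rho$.

Where $E>0$ we also use the parameter $\sigma$ given by $d\sigma=E\,d\tau$. In this parameter, $(x,p/E,m/E)$ solves an autonomous equation which depends smoothly on $\eta$, including at $\eta=0$.

We choose constants in the following order: $\delta>0$ small, then $\eta$ small in terms of $\delta$, then $E_0$ large in terms of both. The constants in $O(\cdot)$ and $\lesssim$ do not depend on these choices or on the solution.

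**3.4 Definition.** A solution of (2) is **admissible** on an interval if
$$E\ge E_0,\qquad r,\rho\le\tfrac{11}2,\qquad |Q|,|C|,L_y,L_z\le1$$
hold on that interval and for 12 further units of $\sigma$ at each end. For $r>0$ put $q=-y\cdot p_y/r$. The solution is **aligned** at a given time if
$$r\ge2,\qquad q>0,\qquad |m|+|p_z|\le\delta q.$$

Reversal preserves admissibility. Admissible solutions satisfy $|p|+|m|\lesssim E$.

**3.5 Lemma.** *There is $\delta_0\in(0,\frac14]$, depending only on $\delta$, such that the following holds for admissible solutions.*

(a) *If $r\ge2$ and the solution is not aligned, then $r$ decreases by $2\delta_0$ within the next unit of $\sigma$.*

(b) *If the solution is aligned, then $\rho<\frac12$.*

*Proof.* For $r>0$ we have
$$E^2=q^2+L_y^2/r^2+|p_z|^2+h^2+\tfrac14(e-f)^2+Q. \tag{3}$$

(a) Suppose $q/E\to1$, $\eta\to0$ and $E\to\infty$, with $r\geq2$. By (3), the quantities $p_z$, $h$ and $e-f$ are $o(E)$. So is $e+\varepsilon f=E-X\cdot p$, and hence so is $m$. A non-aligned state therefore satisfies $q/E\le1-c(\delta)$ for some $c(\delta)>0$. Now use
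$$dr/d\sigma=q/E-a(r)=q/E-1+O(\eta),$$
together with the uniform bound on the $\sigma$-derivative of $q/E$.

(b) In the limit $\delta=\eta=1/E=0$, alignment means $m/E=p_z/E=0$. These equations are preserved by the flow and give $d\rho/d\sigma=a_0(\rho)$. An initial value $\rho\ge\frac12$ then leads to $\rho\geq\frac{13}2$ after 12 units. By compactness and continuous dependence, $\rho$ also exceeds $\frac{11}2$ for parameters near this limit. That contradicts admissibility. ∎

We next record the equations at aligned times. There $s=5-r\in[-\frac12,3]$ and $E=(1+O(\delta))q$. By 3.5(b), $\varepsilon=\zeta(s^4)$. This function is comparable to $s^4$ and satisfies $0\le s\varepsilon_s\le4\varepsilon$. Put
$$\psi=\eta s^{11},\qquad \Delta=E-q,\qquad T=e+\varepsilon f,\qquad c=1-\eta s(0)^{11}\in[\tfrac12,1].$$
Equations (2) give
$$s'=\Delta-\psi E,\qquad q'=E(\psi_sq-\varepsilon_sf)+L_y^2/r^3,\qquad p_z'=-cEp_z. \tag{4}$$
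In particular,
$$|d\log q/d\sigma|\le\tfrac1{10}. \tag{5}$$
By (3) and the identity $T=\psi q+\Delta-c\,z\cdot p_z$,
$$\Delta=\frac{k^2}{E+q}+O\Big(|p_z|+\frac1q\Big),\qquad T=T_0+\frac{k^2}{E+q},\qquad T_0=\psi q+O\Big(|p_z|+\frac1q\Big), \tag{6}$$
where the middle equation defines $T_0$.

Since $2k=T+(1-\varepsilon)f$, we have $k^2\le(T^2+f^2)/2$. Together with $|T|\le\delta q$ this gives
$$|T|\le2|T_0|+\tfrac23f^2/q. \tag{7}$$
Also $0\le h^2=C+f(T-\varepsilon f)$, so $\varepsilon f^2\le1+fT$. If $f\le0$, use $T\ge T_0$. If $0\le f\le\varepsilon q$, use (7). In both cases $\varepsilon f^2\le3+6|f||T_0|$. Hence
$$f\le\varepsilon q\quad\Longrightarrow\quad\varepsilon|f|\lesssim s^2+|T_0|. \tag{8}$$

**3.6 Definition.** An aligned solution is **trapped** at a given time if
$$\eta s^8q\ge1,\qquad f\le\varepsilon q,\qquad |p_z|\le\eta|\psi|q.$$

The next lemma expresses the adiabatic invariance mentioned in the introduction.

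**3.7 Lemma.** *Suppose an admissible solution is trapped at time $\tau_1$. At all later times of its interval it is aligned and satisfies $q\ge q(\tau_1)/2$. Moreover, $q$ grows at most exponentially in $\tau$.*

*Proof.* We use a continuity argument. Assume alignment and the conditions of 3.6, with the first weakened to $\eta s^8q\ge\frac12$. Put $\Psi=|\psi|q$. Then $\Psi\ge|s|^3/2$ and $1/q\lesssim\eta\Psi$, so $T_0=\psi q+O(\eta\Psi)$. By (8),
$$|f|\lesssim\Psi/|s|^5=\eta s^6q,\qquad f^2/q\lesssim\eta\Psi.$$
Now (7) gives $|T|\lesssim\Psi$, and so $|e|\lesssim\Psi/|s|$. Using $h^2=C+ef$ and (6), we obtain
$$|h|\lesssim\Psi/|s|^3=\eta s^8q,\qquad e^2+f^2\lesssim\eta\Psi q,\qquad \Delta=O(\eta\Psi),\qquad T=\psi q+O(\eta\Psi). \tag{9}$$
In particular $|m|+|p_z|\lesssim\eta q$ and $|f|\lesssim\eta\varepsilon q$. Thus the inequalities $|m|+|p_z|\le\delta q$ and $f\le\varepsilon q$ hold strictly.

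Equations (2), (4) and (9) yield
$$s'=-(1+O(\eta))\psi E,\qquad h'=E\psi q-2E\varepsilon f+O(\eta\Psi E).$$
So $|s|$ decreases, which preserves $r\ge2$. Since $d\log|\psi|/d\sigma=O(\eta)$, equations (4) and (5) show that $|p_z|/(|\psi|q)$ is decreasing or zero.

Define
$$\beta=\frac{\varepsilon_s}{2\varepsilon},\qquad\Lambda=q-\beta h.$$
Then $0\le s\beta\le2$ and $|\beta_s|\lesssim s^{-2}$, and $\Lambda=(1+O(\eta))q$ by (9). The terms containing $f$ cancel in $\Lambda'$, leaving
$$\Lambda'=Eq(\psi_s-\beta\psi)+O(\eta\Psi E/|s|).$$
The error includes $L_y^2/r^3$ and $\beta_ss'h$. Since $\psi/s=\eta s^{10}>0$, we have
$$\frac{\Lambda'}{\Lambda}=\big(11-s\beta+O(\eta)\big)\eta s^{10}E,\qquad \frac{|s|'}{|s|}=-\big(1+O(\eta)\big)\eta s^{10}E. \tag{10}$$
Thus $\Lambda$ and $s^8\Lambda$ increase. It follows that $\eta s^8q\ge1-O(\eta)>\frac12$, which closes the continuity argument. It also follows that $q\ge q(\tau_1)/2$.

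By (10), $s^{12}\Lambda$ decreases. Once $|s|\le\frac12$ we have $s\beta=2$, and then $s^{10}\Lambda$ decreases as well. Hence $s^{10}E$ is bounded, and so is $\Lambda'/\Lambda$. ∎

**3.8 Lemma.** *Let $2\le r_1\le5-\delta_0$. If an admissible solution passes from $r=r_1$ to $r=r_1+\delta_0/2$, then it is trapped at some time in between.*

*Proof.* After shortening the interval, $r$ stays between these two values. Let $\sigma_1$ be the initial time, and let $\sigma_2$ be the first time with $r=r_1+\delta_0/4$.

By (3), $dr/d\sigma\lesssim\eta$. Hence both $\sigma_2-\sigma_1$ and the time remaining after $\sigma_2$ are $\gtrsim\delta_0/\eta$. By 3.5(a), the solution is aligned on $[\sigma_1,\sigma_2]$. At $\sigma_2$ we have $s\ge\delta_0/2$ and $s'\le0$. We check the three conditions of 3.6 there.

The inequality $\eta s^8q\ge1$ holds because $E_0$ is large. By (4) and (5),
$$|p_z|/q\le\exp\big(-(\sigma_2-\sigma_1)/4\big)\le\eta\psi$$
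for small $\eta$.

Finally, $s'\le0$ means $\Delta\le\psi E$, so $k^2\lesssim\eta q^2$ by (3). As $(e-f)^2/4\le C+k^2$, we get $|f|\lesssim\sqrt\eta\,q$. Since $\varepsilon\gtrsim\delta_0^4$, this gives $f\le\varepsilon q$ for small $\eta$. ∎

**3.9 Lemma.** *No admissible solution on a bounded half-open $\tau$-interval is always aligned, is never trapped, and satisfies $E\to\infty$ at the open end.*

*Proof.* Suppose there is such a solution. By (5), $|\sigma|\to\infty$ at the open end.

If this is the right end, $|p_z|$ decays at least like $\exp(-\sigma/2)$, while $q$ grows at most like $\exp(\sigma/10)$. If it is the left end, (4), (5) and $|p_z|\le\delta q$ force $p_z=0$. In either case $|p_z|\le q^{-2}$ near the open end.

For large $P$, choose a compact interval $I$ on which $P\le q\le2P$ and at whose endpoints $q$ takes these two values. Its $\tau$-length $|I|$ tends to $0$ as $P\to\infty$. By (4),
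$$\log2\lesssim\int_I\big(1+\eta s^{10}q+|s|^3|f|\big)\,d\tau. \tag{11}$$
Let $J=\{\tau\in I: f>\max(\varepsilon q,P^{2/5})\}$.

*The integrand is bounded outside $J$.* Suppose first that $f\le\varepsilon q$. If $\eta s^8q\ge1$, then
$$\eta|\psi|q\ge\eta(\eta q)^{-3/8}\ge|p_z|,$$
and the solution would be trapped. So $\eta s^8q<1$, which bounds the second term.

If $|s|^3q\le1$, the third term is bounded because $|f|\le q$. Otherwise (8) gives
$$|s|^3|f|\lesssim|s|+\eta s^{10}q+\frac1{|s|q}\lesssim1.$$

If instead $\varepsilon q<f\le P^{2/5}$, then $s^4\lesssim P^{-3/5}$. The second and third terms are then $O(P^{-1/2})$ and $O(P^{-1/20})$.

*The integral over $J$ is small.* On the closure of $J$ we have
$$\varepsilon\le f/q\le\delta,\qquad f^3/q\ge P^{1/5}/2,\qquad |T_0|\lesssim\eta\varepsilon^2q+1/q\lesssim\delta f^2/q.$$
By (7) and (6), therefore,
$$k=\big(\tfrac12+O(\delta)\big)f,\qquad T=\big(\tfrac18+O(\delta)\big)f^2/q. \tag{12}$$
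Equality $f=\varepsilon q$ is impossible there, since it would give
$$h^2=C+\big(-\tfrac78+O(\delta)\big)f^3/q<0.$$

Put $w=h/f$. Then $w^2\le f^{-2}+T/f\lesssim\delta$. A direct computation from (2), followed by (12), gives
$$w'=\frac{k^2-ET}{f}-\frac{(2E-k)C}{f^2}=\big(\tfrac18+O(\delta)\big)f\ \ge\ \frac f{10}. \tag{13}$$

Suppose a component of $J$ contains no endpoint of $I$. Then $f=P^{2/5}$ at both its ends, so $f$ has an interior maximum. Since $f'=(2E-k)fw$, at that maximum $w=0$ and $f''=(2E-k)fw'>0$, a contradiction. Thus $J$ has at most two components, and (13) gives
$$\int_Jf\,d\tau\lesssim\sqrt\delta.$$
On $J$ the integrand of (11) is $\lesssim1+f$, because $\eta s^{10}q\lesssim\varepsilon q\le f$.

Altogether $\log2\lesssim|I|+\sqrt\delta$. This is false for small $\delta$ and large $P$. ∎

*Proof of Theorem 3.3.* Suppose $\tau_*<\infty$. Then $|p|+|m|\to\infty$, and conservation of $Q$ gives $|E|\to\infty$. By the first symmetry we may assume $E\to+\infty$. Rescaling $\tau$, we arrange $|Q|,|C|,L_y,L_z\le1$.

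Since $x$ is bounded, $|E'|$ is at most a constant times $E^2$. Hence $\sigma\to\infty$. Put $\bar r=\limsup r$ and $\bar\rho=\limsup\rho$. By (2),
$$dr/d\sigma\le-a(r)+1+o(1),\qquad d\rho/d\sigma\ge a(\rho)-1-o(1).$$
The first inequality gives $\bar r\le5$. The second gives $\bar\rho\le5$, because $\rho$ is bounded. So the solution is admissible on a final interval.

*Case 1: $\bar r<3$ and $\bar\rho<3$.* Eventually $\varepsilon\equiv1$ near the trajectory. Then $k$ is constant by (2), and conservation of $C$ bounds $m$. The Jacobian of $z\mapsto a(\rho)z/\rho$ is positive semidefinite, so $|p_z|$ is nonincreasing. Consequently
$$E\le a(3)|p_y|+\mathrm{const},\qquad E^2\ge|p_y|^2-1.$$
As $a(3)<1$, this bounds $E$, a contradiction.

*Case 2: $\bar r\ge3$ or $\bar\rho\ge3$.* Pass to the reversal if necessary. We obtain an admissible solution on a bounded half-open interval such that, at the open end, $E\to\infty$ and $\bar r=\limsup r\in[3,5]$.

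This solution is not trapped at any time near the open end. If that end is on the right, the exponential bound of 3.7 excludes it. If it is on the left, 3.7 bounds $q$ at every trapped time by twice its value at the right endpoint.

By 3.8, $r$ does not cross $[\bar r-\delta_0,\bar r-\delta_0/2]$ upwards near the open end. Hence $\liminf r\ge\bar r-\delta_0$ there. By 3.5(a), the solution is then aligned at all times near the open end. This contradicts 3.9. ∎

## 4. Proof of the main results

*Proof of Theorem 1.5.* Fix $\eta$ as in 3.3. Put $F_0=|z|^2-|y|^2$, and choose $R$ with $|X|\ge10$ for $|x|\ge R$. Since $a$ is nondecreasing, $ra(r)+\rho a(\rho)\ge|x||X|/2$.

Consider a covector of the model with $E>0$, $|p|\le2E$ and $|x|\ge R$. Its velocity $x'=EX-p$ satisfies
$$F_0'\ \ge\ 2E|x|\big(\tfrac12|X|-2\big)\ \ge\ \tfrac12|x||x'|>0. \tag{14}$$
In particular, $dF_0$ is timelike for $|x|\ge R$.

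Rescale the normal coordinates at the critical manifolds so that $F=c_i+\kappa F_0$ on disjoint neighborhoods $Z\times\{|x|\le5R\}$. For small $\kappa>0$ these lie in the prescribed neighborhood, and the intervals $I_i=[c_i-\kappa R^2,c_i+\kappa R^2]$ are disjoint. Let $U_i$ be the subset $|x|<R$ of the $i$th neighborhood.

At a regular point of $F$, the dual Lorentzian metrics for which $dF$ is timelike are exactly the tensors $S-\lambda Y\otimes Y$. Here $\lambda>0$, $dF(Y)=1$, and $S\in\mathrm{Sym}^2(\ker dF)$ is positive definite. These triples $(S,\lambda,Y)$ form a convex set.

A partition of unity therefore gives a Lorentzian metric $g$ which equals the model metric on each set $|x|\le4R$, and for which $dF$ is timelike outside $\bigcup U_i$. By (14), the time orientations given by $E$ and by $F$ agree.

Suppose a geodesic $\gamma\colon[0,\tau_*)\to M$ is maximal to the right, with $\tau_*<\infty$. In an auxiliary Riemannian metric, $|\gamma'|\to\infty$. Also $|(\log|\gamma'|)'|\le\mathrm{const}\cdot|\gamma'|$, so $\gamma$ has infinite length.

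Since $g(\gamma',\gamma')$ is constant, the direction of $\gamma'$ approaches one half of the null cone. We treat the future half; for the past half, reverse the inequalities for $F$.

At late times, (14) applies in the model regions, and $F'\ge c'|\gamma'|$ outside $\bigcup U_i$ for some $c'>0$. As $F$ is bounded, $\gamma$ meets $\bigcup U_i$ at arbitrarily late times. Moreover $F\circ\gamma$ can leave an interval $I_i$ only upwards, and then never returns to it. So for some $i$, eventually $F\circ\gamma\in I_i$, and $\gamma$ meets $U_i$ at arbitrarily late times.

By (14), a passage from $|x|=R$ to $|x|=4R$ would increase $F$ by at least $\frac{15}4\kappa R^2$. This exceeds the length of $I_i$. Thus $\gamma$ eventually stays in the compact model region $|x|\le4R$, contradicting Theorem 3.3. ∎

*Proof of Corollary 1.7.* Proposition 2.5 gives a $Z$-function on $W$. Extend it by the coordinate $t$ on the cylinders, and construct $g$ as above with $g=-dt^2+h_\pm$ there. A geodesic which leaves $W$, or stays in a cylinder, is complete in that direction. An incomplete geodesic would therefore eventually stay in $W$, which the preceding argument excludes. ∎

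*Proof of Theorem 1.2.* The closed case follows from 1.5, 1.6 and 2.1.

Let $M$ be noncompact. Then it has a function $t$ without critical points [Hi]. Choose a complete Riemannian metric $b$, and use it for all norms and covariant derivatives. Put $\nu=\nabla t/|\nabla t|$, and define a time-oriented Lorentzian metric $g_0$ by $g_0^{-1}=b^{-1}-2\nu\otimes\nu$.

Let $K=1+|\nabla g_0^{-1}|+|\nabla\nu|$, and let $B_i$ be the closed ball of radius $i$ about a fixed point. Put
$$K_i=\max_{B_i}K,\qquad \ell_i=\big(2\operatorname{osc}_{B_i}t+4\big)\big/\min_{B_i}|dt|.$$
By [MN, Theorem 4.1], every continuous function on $M$ lies below a smooth function $u$ with $\exp(-u)|du|<1$. So we can choose such a $u$ with
$$\exp(u)\ge K+|dt|\ \text{ on }M,\qquad 2u\ge1+K_i\ell_i\ \text{ on }B_i\setminus B_{i-1}.$$
We claim that $g=\exp(2u)g_0$ is complete.

Suppose $\gamma\colon[0,\tau_*)\to M$ is a geodesic, maximal to the right, with $\tau_*<\infty$. Normalize it so that $\kappa=g(\gamma',\gamma')\in[-1,1]$. Let $\xi=g(\gamma',\cdot)$, $P=|\xi|$, $\theta=-\xi(\nu)/P$ and $v=|\gamma'|$. Then
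$$v=\exp(-2u)P,\qquad t'=|dt|\theta v,\qquad\kappa=\exp(-2u)(1-2\theta^2)P^2.$$
Hamilton's equations give $|\nabla_{\gamma'}\xi|\le KvP+|\kappa||du|$. Since $P\ge|\kappa|\exp(u)$, it follows that
$$|(\log P)'|\le Kv+1,\qquad|\theta'|\le3Kv+2.$$

Where $|\theta|\le\frac12$ we have $v\le2\exp(-u)$. There, consequently, $|\theta'|\le8$ and $|dt|v\le2$. So $\theta$ crosses $[-\frac12,\frac12]$ only finitely often.

After discarding an initial segment, and replacing $t$ by $-t$ if necessary, we have $\tau_*\le1$ and $\theta\ge-\frac12$. Then $|dt|v\le2t'+4$ throughout. As long as $\gamma$ stays in $B_i$, its length is therefore at most $\ell_i$, and
$$P\le P(0)\exp(1+K_i\ell_i).$$

Since $\gamma$ cannot be extended, it must leave every $B_i$. Before its first exit from $B_i$, it satisfies $v\le P(0)$ on $B_i\setminus B_{i-1}$. Crossing each such shell thus takes affine time at least $1/P(0)$. This contradicts $\tau_*<\infty$. ∎
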